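\documentclass[letterpaper,reqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb, enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\phi{\varphi}
\def\epsilon{\varepsilon}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ba}{\mathfrak{a}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Val}{Val}
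\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Nlc}{Nlc}

\title[The connectedness principle in positive characteristic]{The Koll\'ar-Shokurov connectedness principle\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The connectedness principle of Koll\'ar and Shokurov states that the non-klt locus of a log Fano contraction is connected along each fiber. Its classical proof uses a vanishing theorem that fails in positive characteristic. We prove the principle in every dimension and every positive characteristic, without resolution of singularities. We also show that the non-log canonical locus is connected along each fiber when the anti-log canonical divisor is only nef. For pairs with a log resolution, we obtain the nef and big form of the principle, and show that intersections of log canonical centers are unions of log canonical centers.
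\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal variety, and $D$ an $\R$-divisor such that $K_X+D$ is $\R$-Cartier. The \textit{non-klt locus} $\Nklt(X,D)$ is the union of the centers of the divisors over $X$ with log discrepancy at most zero. The \textit{non-lc locus} $\Nlc(X,D)$ is defined likewise, using divisors with negative log discrepancy.

Positivity of $-(K_X+D)$ restricts the shape of these sets. In characteristic zero, Shokurov \cite{Sh} and Koll\'ar \cite[Theorem~17.4]{Ko} showed that if $D$ is effective and $-(K_X+D)$ is ample, or nef and big, over the base of a contraction, then $\Nklt(X,D)$ meets each fiber in a connected set. Koll\'ar's proof is an application of Kawamata-Viehweg vanishing. That theorem is false in positive characteristic, which leaves the following:

\begin{ques}
\label{ques}
Does the connectedness principle hold in characteristic $p>0$?
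\end{ques}

The answer is yes for surfaces, see Tanaka \cite{Ta}, and for threefolds with $p>5$, by Birkar \cite{Bi1}, Nakamura-Tanaka \cite{NT}, and Filipazzi-Waldron \cite{FW}. The arguments for threefolds use the minimal model program. To our knowledge, the question has remained open in dimension at least four, even for simple normal crossing pairs. We answer it in all dimensions and for all $p$.

To state the result, recall that a divisor $G$ on $X$ is \textit{very exceptional} over $Z$ if no component of $G$ dominates $Z$, and each prime divisor of $Z$ is the image of a prime divisor of $X$ that is not a component of $G$. The negative part of $D$ has this property if $D$ is effective, or if $X\to Z$ is birational and the image of $D$ is effective.

\begin{thmA}[Theorem~\ref{thm:nlc}, Corollary~\ref{cor:nklt}]
Let $\pi\colon X\to Z$ be a contraction over an algebraically closed field of characteristic $p>0$, and $z\in Z$ a closed point. Let $(X,D)$ be a pair such that $-(K_X+D)$ is $\pi$-nef and the negative part of $D$ is very exceptional over $Z$. Then $\Nlc(X,D)\cap\pi^{-1}(z)$ is connected. Moreover, $\Nklt(X,D)\cap\pi^{-1}(z)$ is connected under any one of these hypotheses:
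\begin{enumerate}[\quad\rm(1)]
\item $-(K_X+D)$ is $\pi$-ample,
\item $(X,D)$ has a log resolution, and $-(K_X+D)$ is $\pi$-big,
\item $(X,D)$ has a log resolution, and $\Nklt(X,D)$ does not dominate $Z$.
\end{enumerate}
\end{thmA}

Case~(2) covers the setting of \cite[Theorem~5.48]{KM} for projective morphisms, where $X$ is smooth and $D$ has simple normal crossings. Case~(3) gives the connectedness of the Kontsevich-Soibelman skeleton of a simple normal crossing degeneration of Calabi-Yau varieties; see Corollary~\ref{cor:skeleton}. Log resolutions exist in dimension three \cite{CP}, so all cases are unconditional there, including for $p\le5$.

We do not know how to remove the log resolution from (2) and (3). Nor do we treat the bound of two connected components in the general nef case, which is known in characteristic zero \cite{Bi2,FS} and for threefolds with $p>5$ \cite{FW}.

One step of our proof is related to an idea of Singh, Takagi, and Varbaro \cite{STV}. They measure singularities of a graded ring by the trace of Frobenius, and control the resulting thresholds by degrees: the $p^{-e}$-linear maps form the $(1-p^e)$-th symbolic power of the canonical module, and the degrees of its generators govern the threshold of the maximal ideal \cite[Proposition~3.5 and Theorem~4.1]{STV}. We apply $p^{-e}$-linear maps to filtrations on a section ring of $X$. Nefness of $-(K_X+D)$ provides $p^{-e}$-linear maps with arbitrarily small degree shift.

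Suppose that the non-lc locus splits into two pieces. Each piece defines a filtration on which these maps gain a definite amount, and the same is true of the average of the two filtrations. The gain passes to the valuations in the Shilov boundary of the average, which therefore have negative log discrepancy, and so are centered in one of the two pieces. We show that this is incompatible with the connectedness of $\pi^{-1}(z)$.

Several ingredients come from elsewhere. The average of two filtrations was used in characteristic zero by Xu-Zhuang \cite{XZ}. Its compatibility with Frobenius is a quantitative form of the fact that sums of compatible ideals are compatible, as in Schwede \cite{Sc}. Log discrepancies of arbitrary valuations were defined through Frobenius by Canton \cite{Ca}, who compared them with the usual ones in the presence of resolutions. To avoid resolutions, we prove an approximation result, Theorem~\ref{thm:approx}.

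The same method applies to local rings, and yields:

\begin{thmB}[Theorem~\ref{thm:centers}]
Let $(X,D)$ be a log canonical pair over an algebraically closed field of characteristic $p>0$, with $D$ effective, that has a log resolution.
\begin{enumerate}[\quad\rm(1)]
\item The intersection of two log canonical centers is a union of log canonical centers.
\item The normalization of a minimal log canonical center is a universal homeomorphism.
\end{enumerate}
\end{thmB}

In characteristic zero, (1) holds and minimal centers are normal; see Ambro \cite{Am}. Normality fails in every positive characteristic \cite{Ber,CT}, so (2) cannot be improved in that direction. For $\Q$-factorial plt threefolds, (2) is due to Hacon-Witaszek \cite{HW}.

\medskip

We work over an algebraically closed field $k$ of characteristic $p>0$. Varieties are integral and quasi-projective. A \textit{pair} $(X,D)$ consists of a normal variety and an $\R$-divisor, not necessarily effective, with $K_X+D$ $\R$-Cartier. A \textit{contraction} is a projective morphism $\pi\colon X\to Z$ of normal varieties with $\pi_*\sO_X=\sO_Z$. Log resolutions are projective, and the empty set is connected.

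\section{Preliminaries on log discrepancies}

This section expresses log discrepancies in terms of Frobenius, and shows that arbitrary valuations detect the same non-lc locus as divisors.

Let $K$ be a function field of transcendence degree $n$ over $k$. Write $\Val(K)$ for the set of valuations $K^\times\to\R$ that are trivial on $k$, with the topology of pointwise convergence. A valuation is \textit{divisorial} if it is a positive multiple of $\ord_E$ for a prime divisor $E$ on a normal model. This property is preserved by extension and restriction along finite field extensions.

The center of a valuation on a model $X$ is a scheme-theoretic point; for a divisor over $X$, we use the same word for the closure of that point. If $v$ has a center on $X$, then $v(\ba)$ and $v(G)$ are defined for nonzero ideal sheaves $\ba$ and $\R$-Cartier divisors $G$. They are continuous in $v$, and $v(G)\ge0$ if $G$ is effective.

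Set $q=p^e$. An additive map $\phi$ is \textit{$p^{-e}$-linear} if $\phi(g^qf)=g\phi(f)$. A nonzero $\eta\in\Omega^n_{K/k}$ determines a $p^{-1}$-linear map $T=T_\eta\colon K\to K$, such that the Cartier operator sends $f\eta$ to $T(f)\eta$. If $t_1,\dots,t_n$ is a separating transcendence basis and $\eta=d\log t_1\wedge\dots\wedge d\log t_n$, then
\begin{equation}
\label{eq:T}
T\Big(\sum_{0\le\alpha_i<p}g_\alpha^p\,t^\alpha\Big)=g_0.
\end{equation}
We use two standard properties of this trace map, see \cite[Section~1.3]{BK}.
\begin{enumerate}
\item[(T1)] If $X$ is a normal model, $K_X=\dv(\eta)$, and $H$ is a Cartier divisor, then $T^e$ maps the subsheaf $\sO_X(qH+(1-q)K_X)$ of $K$ into $\sO_X(H)$.
\item[(T2)] Let $B$ be a regular domain essentially of finite type over $k$, with fraction field $K$, such that $\eta$ generates $\Omega^n_{B/k}$. Then $T^e$ generates the module of $p^{-e}$-linear maps on $B$. Hence, for nonzero $y\in B$, one has $1\in T^e(yB)$ for all large $e$.
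\end{enumerate}

\begin{defn}[{cf.~\cite{Ca}}]
For $v\in\Val(K)$ and a nonzero $p^{-e}$-linear map $\phi\colon K\to K$, set
\[
\delta_v(\phi)=\sup\{v(f)-q\,v(\phi(f))\mid \phi(f)\ne0\}\ \in\ \R\cup\{\infty\}.
\]
Set $A_\eta(v)=\delta_v(T_\eta)/(p-1)$. If $(X,D)$ is a pair with $K_X=\dv(\eta)$, and $v$ has a center on $X$, the \textit{log discrepancy} of $v$ is
\[
A_{X,D}(v)=A_\eta(v)-v(K_X+D).
\]
\end{defn}

These are lower semicontinuous functions of $v$. The expression in the supremum is unchanged when $f$ is multiplied by a $q$-th power, so $f$ may be taken in any subring with fraction field $K$. If $\phi'$ is a nonzero $p^{-e'}$-linear map and $h\in K^\times$, then
\begin{equation}
\label{eq:delta}
\delta_v(\phi(h\,\cdot))=\delta_v(\phi)-v(h),\qquad \delta_v(\phi\circ\phi')=\delta_v(\phi')+p^{e'}\delta_v(\phi).
\end{equation}
The first formula is clear. For the second, put $q'=p^{e'}$ and write
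\[
v(f)-qq'v(\phi\phi'f)=[v(f)-q'v(\phi'f)]+q'[v(\phi'f)-qv(\phi\phi'f)].
\]
Replacing $f$ by $g^{q'}f$ fixes the first bracket and makes $\phi'f$ arbitrary, so the suprema add. In particular, $\delta_v(T_\eta^e)=(q-1)A_\eta(v)$.

\begin{lem}
\label{lem:basic}
With this notation, the following hold.
\begin{enumerate}[\quad\rm(1)]
\item $A_{g\eta}(v)=A_\eta(v)+v(g)$. Thus $A_{X,D}$ is independent of $\eta$, and is unchanged by crepant birational pullback.
\item For $\eta$ as in \eqref{eq:T}, one has $A_\eta(v)\ge0$. Equality holds if $K=k(t_1,\dots,t_n)$ and $v$ is monomial in the $t_i$.
\item $A_{X,D}(\ord_E)$ is the usual log discrepancy of $E$.
\item Suppose that $X$ is smooth at the center of $v$, and that $D=\sum d_i\dv(t_i)$ there, for a regular system of parameters $t_1,\dots,t_r$. Then $A_{X,D}(v)=\alpha+\sum(1-d_i)v(t_i)$, where $\alpha\in[0,\infty]$ does not depend on the $d_i$.
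\item Let $t$ be an indeterminate and $w\in\Val(K(t))$. Then $A_{\eta\wedge d\log t}(w)\ge A_\eta(w|_K)$. Equality holds if $w$ is graded, that is, $w(\sum g_mt^m)=\min w(g_mt^m)$.
\item Let $G$ be an effective Cartier divisor containing the singular locus of $X$ and the supports of $K_X$ and $D$. For each real $M$, the valuations centered on $X$ with $v(G)\le M$ and $A_{X,D}(v)\le0$ form a compact set.
\end{enumerate}
\end{lem}

\begin{proof}
(1) One has $T_{g\eta}(f)=T_\eta(g^{1-p}f)$, so \eqref{eq:delta} applies.

(2), (3) The inequality holds since $T(1)=1$. By \eqref{eq:T}, equality holds whenever
\[
v\Big(\sum g_\alpha^pt^\alpha\Big)=\min v(g_\alpha^pt^\alpha)\quad\text{for all }g_\alpha\in K.
\]
This is the case for monomial valuations. It is also the case for $\ord_E$, if $t_1$ is a uniformizer and $t_2,\dots,t_n$ lift a separating transcendence basis of $k(E)$. Then $\eta$ has a simple pole along $E$, so (1) gives $A_{\eta'}(\ord_E)=1+\ord_E(\eta')$ for every $\eta'$.

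(4) Complete $t_1,\dots,t_r$ by lifts of a separating transcendence basis of the residue field, and take $\alpha=A_\eta(v)$ with $\eta$ as in \eqref{eq:T}.

(5) The map $T_{\eta\wedge d\log t}$ sends $gt^m$ to $T_\eta(g)t^{m/p}$ if $p$ divides $m$, and to zero otherwise. Both assertions follow.

(6) This is an analogue of the compactness used in \cite{JM}. Taking a finite cover, we may assume that $X=\Spec B$ and $G=\dv(c)$. For nonzero $y\in B$, (T2) gives $T^e(yy')=1$ with $y'\in B[1/c]$. Hence $0\le v(y)\le(q-1)A_\eta(v)-v(y')$. Both $v(K_X+D)$ and $-v(y')$ are at most a constant times $v(c)$, so $v(y)$ is bounded on the given set. The set is closed by semicontinuity, and so is compact by Tychonoff's theorem.
\end{proof}

The next proof uses the norm of the field trace, a logarithmic different; compare \cite{Te}.

\begin{lem}
\label{lem:lift}
Let $K/F$ be a finite separable extension of function fields, and $\eta$ a nonzero element of $\Omega^n_{F/k}$. Let $w\in\Val(K)$ satisfy $A_\eta(w)<\infty$, and set $v=w|_F$. Suppose that $v_j\to v$ in $\Val(F)$ and $A_\eta(v_j)\le A_\eta(v)$. Then, for each $\epsilon>0$, there are extensions $w_j$ of $v_j$ with $w_j\to w$ and $A_\eta(w_j)<A_\eta(w)+\epsilon$ for large $j$.
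\end{lem}

\begin{proof}
The map $T$ on $K$ extends the one on $F$, so $A_\eta(v)\le A_\eta(w)<\infty$. Thus $T$ extends continuously to the completion $\widehat F_v$. Let $\tau_w\colon K\to\widehat F_v$ be the restriction of the trace of $\widehat K_w/\widehat F_v$. It is nonzero, and
\[
\gamma(w):=\sup\{w(f)-v(\tau_wf)\mid\tau_wf\ne0\}\le0.
\]
Since $K=FK^p$ and $\tau_w(y^p)=\tau_w(y)^p$, one has $\tau_wT=T\tau_w$. Compute the supremum of $w(f)-pv(\tau_wTf)$ from each of these factorizations, as in the proof of \eqref{eq:delta}. This gives $\delta_w(T)+p\gamma(w)=\gamma(w)+\delta_v(T)$, that is,
\begin{equation}
\label{eq:different}
A_\eta(w)=A_\eta(v)-\gamma(w).
\end{equation}
The same formula holds for each extension of $v_j$, because $A_\eta(v_j)$ is finite.

Choose $f$ with $w(f)-v(\tau_wf)>\gamma(w)-\epsilon$. By weak approximation, we may assume that $w'(f)>v(\tau_wf)$ for all extensions $w'\ne w$ of $v$. The trace $\Tr=\Tr_{K/F}$ is the sum of the local traces, so $v(\Tr f)=v(\tau_wf)$. For the same reason, $v_j$ has an extension $w_j$ with
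\[
w_j(f)\le v_j(\tau_{w_j}f)\le v_j(\Tr f).
\]
For $y\in K^\times$, the minimal polynomials of $y$ and $1/y$ show that $w_j(y)$ is bounded, so the $w_j$ lie in a compact set. A cluster point is an extension $w'$ of $v$ with $w'(f)\le v(\Tr f)$, and hence equals $w$. Thus $w_j\to w$. For large $j$, we get
\[
\gamma(w_j)\ge w_j(f)-v_j(\Tr f)>\gamma(w)-\epsilon,
\]
and \eqref{eq:different} finishes the proof.
\end{proof}

\begin{thm}
\label{thm:approx}
Let $v$ be a nontrivial valuation with center $\xi$ on $X$ and $A_{X,D}(v)<\infty$, and let $\epsilon>0$. Then each neighborhood of $v$ contains a divisorial valuation $v'$ with center $\xi$ and $A_{X,D}(v')<A_{X,D}(v)+\epsilon$.
\end{thm}

\begin{proof}
We may replace $A_{X,D}$ by $A_\eta$, and change $\eta$ at will, since this alters it by a continuous function.

We make a preliminary observation. Let $y_1,\dots,y_n$ be a separating transcendence basis, and let elements $t_i\in K$ be given for some of the indices $i$. Replacing $y_i$ by $t_i+h^py_i$ for these indices gives a separating transcendence basis for all but finitely many $h\in K$, since the Jacobian is a monic polynomial in $h^p$.

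Choose $t_1,\dots,t_d\in\sO_{X,\xi}$ lifting a transcendence basis of $k(\xi)$. By the observation, with $y_i\in\sO_{X,\xi}$ and $h\in\m_\xi$, we may assume that they are part of a separating transcendence basis of $K$. The valuation $v$ is trivial on $k_1=k(t_1,\dots,t_d)$.

Every valuation near $v$ that is trivial on $k_1$ has center $\xi$. Indeed, write $\sO_{X,\xi}=B_\n$, with $B$ of finite type over $k_1$ and $\n$ maximal. Each generator $y$ of $B$ satisfies $P_y(y)\in\n$ for a monic polynomial $P_y$ over $k_1$. It suffices that the valuation be positive on these finitely many elements and on generators of $\n$.

Let $s\le n-d$ be the rational rank of $v$; we use descending induction on $s$. By the observation, with $v(h)$ large, there is a separating transcendence basis $t_1,\dots,t_n$ extending the given elements, such that $v(t_{d+1}),\dots,v(t_{d+s})$ are linearly independent over $\Q$. Set $F=k(t_1,\dots,t_n)$.

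If $d+s=n$, then $v|_F$ is monomial. It is a limit of monomial valuations with rational weights, the first $d$ of which are zero. These are divisorial, and the result follows from Lemmas~\ref{lem:basic}~(2) and~\ref{lem:lift}.

Suppose that $d+s<n$. Set $F_0=k(t_1,\dots,t_{n-1})$, $t=t_n$, and $\eta=dt_1\wedge\dots\wedge dt_n$. Extend $v|_F$ to $\overline{F_0}(t)$, and set $\rho=\sup\{v(t-a)\mid a\in\overline{F_0}\}$. Define operators $\partial_j$ on polynomials by $P(t+y)=\sum_j(\partial_jP)y^j$. For real $r<\rho$, Gauss's lemma shows that
\[
v_r(P)=\min_j\,\{v(\partial_jP)+jr\}
\]
defines a valuation. It agrees with $v$ on $\overline{F_0}$, and $v_r(t-a)=\min\{v(t-a),r\}$. Thus $v_r$ takes the value $r$, and $v_r\to v$ as $r\to\rho$. For $r$ outside a countable set, $v_r|_F$ has rational rank greater than $s$.

For $a\in F_0$, the element $T(at^i)$ is zero unless $i=pm+p-1$, in which case it equals $T_0(a)t^m$, where $T_0$ is the trace map of $dt_1\wedge\dots\wedge dt_{n-1}$. Since $\binom{pm+p-1}{pj}\equiv\binom mj$ modulo $p$, we have $\partial_jT=T\partial_{pj}$. For $P\in F_0[t]$, it follows that
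\[
p\,v_r(TP)=\min_j\,\{p\,v(T\partial_{pj}P)+pjr\}\ge v_r(P)-\delta_{v|_F}(T).
\]
Hence $A_\eta(v_r|_F)\le A_\eta(v|_F)$. Lemma~\ref{lem:lift} now gives a valuation of $K$ arbitrarily near $v$, trivial on $k_1$ and of larger rational rank, at which $A_\eta$ is less than $A_\eta(v)+\epsilon/2$. Apply the inductive hypothesis to it.
\end{proof}

\begin{cor}
\label{cor:detect}
If $A_{X,D}(v)<0$, then the center of $v$ lies in $\Nlc(X,D)$. Conversely, each closed point $x\in\Nlc(X,D)$ is the center of a divisor with negative log discrepancy.
\end{cor}

\begin{proof}
The trivial valuation has log discrepancy zero, so the first assertion follows from Theorem~\ref{thm:approx}.

For the second, let $E$ be a divisor with log discrepancy $a<0$ whose center contains $x$; we may assume that the center is larger than $x$. Realize $E$ on a normal projective model $Y$ over $X$ that dominates the blow-up of $x$. Then $E$ has a codimension one point $y$ over $x$. Resolve the two-dimensional scheme $\Spec\sO_{Y,y}$, so that $E$ and the crepant pullback of $D$ have simple normal crossings \cite{Li}. At a closed point of $E$, take regular parameters $t_1,t_2$ adapted to these divisors, with $t_1$ defining $E$. The monomial valuation with weights $(j,1)$ is divisorial, has center $x$, and has log discrepancy $ja$ plus a constant. Take $j$ large.
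\end{proof}

Lastly, we recall \textit{Izumi's theorem}, in the form due to Rees \cite{Re}; see also \cite[Theorem~1.2]{HS}. If $u,u'$ are divisorial valuations centered at the maximal ideal of a normal local domain essentially of finite type over $k$, then $u'\le Cu$ on that ring, for some constant $C$.

\section{Local case}

We show how a filtration that is compatible with a $p^{-e}$-linear map produces valuations of small log discrepancy. Theorem~B is a first application.

Let $R$ be an $\N$-graded domain over $k$ whose fraction field is a function field. We do not assume that $R$ is Noetherian, and we allow $R=R_0$.

\begin{defn}
A \textit{filtration} on $R$ is a decreasing family of homogeneous ideals $(I_\lambda)_{\lambda\ge0}$ with $I_0=R$, $I_\lambda I_\mu\subseteq I_{\lambda+\mu}$, and $I_\lambda\ne R$ for $\lambda>0$. Set
\[
\nu(f)=\sup\{\lambda\mid f\in I_\lambda\},\qquad \bar\nu(f)=\lim_{l\to\infty}\nu(f^l)/l.
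\]
Let $\phi\colon R\to R$ be a nonzero $p^{-e}$-linear map.
\begin{enumerate}[\quad\rm(1)]
\item The map $\phi$ has \textit{gain} $a\ge0$ if $\phi(I_\lambda)\subseteq I_{a+(\lambda-a)/q}$ for all $\lambda\ge0$.
\item A nonzero $c\in R$ is a \textit{weak test element} for $\phi$ if, for each nonzero $f\in R$, some $\phi^i(fR)$ with $i\ge1$ contains a power of $c$.
\end{enumerate}
\end{defn}

If $\phi$ has gain $a$, then so do its iterates. A \textit{semivaluation} is a map $w\colon R\to[0,\infty]$ that satisfies the axioms of a valuation, except that it may be infinite on nonzero elements. It is \textit{graded} if $w(f)$ is always the least value of a homogeneous component of $f$.

\begin{prop}
\label{prop:shilov}
For each filtration on $R$, there is a set $\Gamma$ of graded semivaluations with
\begin{equation}
\label{eq:boundary}
\bar\nu(f)=\min_{w\in\Gamma}w(f)\quad\text{for all }f\in R,
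\end{equation}
such that the following hold for every $w\in\Gamma$, every $a\ge0$, and every $\phi$ of gain $a$.
\begin{enumerate}[\quad\rm(1)]
\item If $w(c)<\infty$ for a weak test element $c$ for $\phi$, then $w$ is a valuation.
\item If $w$ is a valuation, then $\delta_w(\phi)\le-a(q-1)$.
\end{enumerate}
\end{prop}

\begin{proof}
The semivaluations $w\ge\nu$ form a compact subset of $[0,\infty]^R$. This set satisfies \eqref{eq:boundary} by the spectral radius formula \cite[Theorem~1.3.1]{Be}, applied to the completion of $R$ for the seminorm $\exp(-\nu)$. Replacing $w$ by $\sum f_m\mapsto\min w(f_m)$, we see that the closed subset of graded semivaluations also satisfies \eqref{eq:boundary}. By compactness and Zorn's lemma, it contains a minimal closed subset $\Gamma$ with this property.

Choose $y$ with $\phi(y)\ne0$, and set $b=\phi(y)^2$. Since $\phi(y\phi(y)^qr^q)=br$, we have $bR\subseteq\phi(bR)$, and so $b\in\phi^i(R)$ for all $i$. If $\bar\nu(f)>\lambda\ge0$, then $f^{q^i}\in I_{\lambda q^i}$ for large $i$, whence
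\[
bf\in\phi^i(f^{q^i}R)\subseteq I_\lambda.
\]
Now fix any $i\ge1$, and set $Q=q^i$ and $\Phi=\phi^i(b\,\cdot)$. It follows that
\begin{equation}
\label{eq:gainbar}
\bar\nu(\Phi f)\ge a+(\bar\nu(f)-a)/Q\quad\text{for all }f\in R.
\end{equation}
We claim that each $w\in\Gamma$ satisfies the same inequality:
\begin{equation}
\label{eq:gainw}
w(\Phi f)\ge a+(w(f)-a)/Q\quad\text{for all }f\in R.
\end{equation}
If not, there are $f\in R$ and real numbers $\alpha,\beta$ with $\alpha<a+(\beta-a)/Q$, such that the open set
\[
U=\{w\in\Gamma\mid w(\Phi f)<\alpha,\ w(f)>\beta\}
\]
is nonempty. By minimality, some $g\in R$ satisfies $\bar\nu(g)<\min_{w\in\Gamma\setminus U}w(g)$. Choose $w_0\in U$ with $w_0(g)=\bar\nu(g)$. Considering $U$ and its complement separately, we find that $\bar\nu(g^{lQ}f)\ge lQ\bar\nu(g)+\beta$ for large $l$. Then \eqref{eq:gainbar} gives
\[
l\bar\nu(g)+\alpha>w_0(g^l\Phi f)\ge\bar\nu(\Phi(g^{lQ}f))\ge l\bar\nu(g)+a+(\beta-a)/Q.
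\]
This contradiction proves \eqref{eq:gainw}.

(1) Given $f\ne0$, write a power of $c$ as $\phi^i(bfr)$ with $r\in R$. By \eqref{eq:gainw}, $w(fr)$ is finite, and hence so is $w(f)$.

(2) By \eqref{eq:delta} and \eqref{eq:gainw},
\[
\frac{Q-1}{q-1}\,\delta_w(\phi)-w(b)=\delta_w(\Phi)\le-a(Q-1).
\]
Divide by $Q-1$, and let $i$ tend to infinity.
\end{proof}

A \textit{log canonical center} of a log canonical pair is the center of a divisor of log discrepancy zero. Given a log resolution, these are the images of the strata of the coefficient one part of the crepant pullback of $D$.

\begin{thm}
\label{thm:centers}
Let $(X,D)$ be a log canonical pair, with $D$ effective, that has a log resolution.
\begin{enumerate}[\quad\rm(1)]
\item If $W_1,W_2$ are log canonical centers, then so is each irreducible component of $W_1\cap W_2$.
\item If $W$ is a minimal log canonical center, then its normalization morphism is a universal homeomorphism.
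\end{enumerate}
\end{thm}

\begin{proof}
(1) After blowing up strata, we have a log resolution $Y$ containing prime divisors $E_i$ of log discrepancy zero with images $W_i$. Let $x$ be the generic point of a component of $W_1\cap W_2$, and set $R=\sO_{X,x}$ and $v_i=\ord_{E_i}$. Let $I_\lambda$ be the ideal generated by the elements $f\in R$ with $v_1(f)+v_2(f)\ge2\lambda$. This is a filtration.

Choose a point of $E_i$ over $x$, and let $u_i$ be the order of vanishing on $Y$ at that point. Then $u_i\ge v_i$ on $R$. By Izumi's theorem, $u_2\le Cu_1$ on $R$, so $u_1\ge2\lambda/(1+C)$ on $I_\lambda$. Hence $\bar\nu$ is finite on nonzero elements.

Write $K_X+D=\sum r_j\dv(g_j)$ near $x$, with $g_j\in R$ and $r_j\in\R$. For each $e\ge1$, set
\[
h_e=\prod_jg_j^{\lceil(q-1)r_j\rceil},\qquad\phi_e=T^e(h_e\,\cdot).
\]
Since $D$ is effective, $\phi_e$ preserves $R$ by (T1). For a valuation $v$ that is nonnegative on $R$, \eqref{eq:delta} gives
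\begin{equation}
\label{eq:local}
(q-1)A_{X,D}(v)-\sum_jv(g_j)\le\delta_v(\phi_e)\le(q-1)A_{X,D}(v).
\end{equation}
In particular, $v_i(\phi_ef)\ge v_i(f)/q$ for $i=1,2$, so $\phi_e$ has gain $0$.

Choose a nonzero $c\in R$ such that $R[1/c]$ is regular, with $\eta$ a generator of its canonical module and each $g_j$ a unit. By (T2), $c$ is a weak test element for each $\phi_e$. Since $\bar\nu(c)$ is finite, Proposition~\ref{prop:shilov} gives a valuation $w\in\Gamma$ with $\delta_w(\phi_e)\le0$ for all $e$. Letting $e$ tend to infinity in \eqref{eq:local}, we get $A_{X,D}(w)\le0$.

The valuation $w$ is positive on the ideals of both $W_1$ and $W_2$, so its center is $x$. By Lemma~\ref{lem:basic}~(4), its center on $Y$ is the generic point of a stratum of the coefficient one part. This proves (1).

(2) Suppose that $W$ has two branches at a closed point. On a suitable \'etale neighborhood, the preimage of $W$ then has two distinct irreducible components that meet. Pulling back the log resolution shows that the log canonical centers there are the components of the preimages of those of $(X,D)$. By (1), $W$ contains a log canonical center of smaller dimension, a contradiction. So the normalization of $W$ is finite and bijective on $k$-points, and hence is a universal homeomorphism.
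\end{proof}

\section{Projective case}

We now apply Proposition~\ref{prop:shilov} to section rings in order to prove Theorem~A. The assertions are local on the base, so we let $\pi\colon X\to Z=\Spec O$ be a contraction with affine base. Set $K=k(X)$.

For a very ample divisor $H$ and a reduced divisor $G$ on $X$, consider the graded subrings
\[
S=\bigoplus_{m\ge0}H^0(X,mH)t^m\ \subseteq\ S'=\bigoplus_{m\ge0}H^0(X\setminus G,mH)t^m
\]
of $K[t]$. The ring $S$ is normal and finitely generated over $O$, with fraction field $K(t)$. A valuation $v$ centered on $X$ will always be extended to the graded valuation of $K(t)$ with $v(t)=v(H)$. It is then nonnegative on $S$, and is zero on some element of $S_1$.

Let $u,u'$ be integer-valued divisorial valuations with the same center $\q$ on $Z$. Adding the degree to each gives divisorial valuations of $K(t)$ centered at $\q+S_+$. By Izumi's theorem, there is a constant $C$ such that
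\begin{equation}
\label{eq:izumi}
u'(f)\le C(u(f)+m)\quad\text{for all }m\ge0\text{ and }f\in(S_m)_\q.
\end{equation}

The hypothesis on the negative part of $D$ is used only through the following property.

\begin{defn}
A reduced divisor $G$ has \textit{bounded poles} if there is a Cartier divisor $H'$ such that $H^0(X\setminus G,mH)\subseteq H^0(X,mH')$ for all $m\ge0$.
\end{defn}

The same then holds with any Cartier divisor in place of $H$, since each is, up to linear equivalence, at most a multiple of $H$.

\begin{lem}
\label{lem:poles}
Let $G$ be a reduced divisor on $X$.
\begin{enumerate}[\quad\rm(1)]
\item If $G$ is very exceptional over $Z$, then it has bounded poles.
\item Let $\mu\colon Y\to X$ be a birational contraction, and $G_Y$ a reduced divisor with $\mu_*G_Y\le G$. If $G$ has bounded poles, then so does $G_Y$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For all but finitely many primes $\q\subset O$ of height at most one, including the zero ideal, we have $S'_\q=S_\q$. Let $\q$ be one of the others, and $\varpi$ a uniformizer of $O_\q$. Let $G_0,\dots,G_r$ be the prime divisors over $\q$, with $G_0$ not in $G$.

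Given a nonzero $f\in S'_m$, let $j$ be the least integer with $\varpi^jf\in S_\q$. Then $\ord_{G_i}(\varpi^jf)<\ord_{G_i}(\varpi)$ for some $i$. If $j>0$, then \eqref{eq:izumi} gives
\[
j\le\ord_{G_0}(\varpi^jf)\le C'(m+1),
\]
with $C'$ independent of $f$ and $m$. Applying this to the powers of $f$, we see that its pole orders along the $G_i$ are at most a constant times $m$. So there is a nonzero $b_1\in O$ with $b_1^mS'_m\subseteq S_\q$ for all $m\ge0$ and all $\q$ of height at most one.

By Noether normalization, there is a polynomial subring $O[y_1,\dots,y_l]$ of $S$ over which $S$ becomes finite after tensoring with $\Frac O$. Let $\widetilde S\subseteq S$ be its integral closure in $K(t)$. By going-down, height one primes of $\widetilde S$ contract to primes of $O$ of height at most one. Hence $\widetilde S$ is the intersection of the $\widetilde S_\q$ over these primes. Since $S$ is finitely generated, there is a nonzero $b_2\in O$ with $b_2^mS_m\subseteq\widetilde S$ for all $m$. Therefore $(b_1b_2)^mS'_m\subseteq\widetilde S\subseteq S$, and we may take $H'=H+\dv(b_1b_2)$.

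(2) Each Cartier divisor on $Y$ is, up to linear equivalence, at most a multiple of $\mu^*H$. As $X$ is normal, we have
\[
H^0(Y\setminus G_Y,m\mu^*H)\subseteq H^0(X\setminus G,mH)\subseteq H^0(Y,m\mu^*H').\qedhere
\]
\end{proof}

In view of Lemma~\ref{lem:poles}~(1), the next theorem contains the first assertion of Theorem~A.

\begin{thm}
\label{thm:nlc}
Let $(X,D)$ be a pair such that $-(K_X+D)$ is $\pi$-nef, and the support $G$ of the negative part of $D$ has bounded poles. Then $\Nlc(X,D)\cap\pi^{-1}(z)$ is connected for each closed point $z\in Z$.
\end{thm}

\begin{proof}
We may assume that $\dim Z\ge1$. Indeed, taking the product with $\mathbb G_m$ preserves the hypotheses, and replaces the non-lc locus by its product with $\mathbb G_m$, by Lemma~\ref{lem:basic}~(5) and Corollary~\ref{cor:detect}.

Suppose that $N=\Nlc(X,D)\cap\pi^{-1}(z)$ is disconnected. Then there are closed subsets $N_1,N_2$ of $\pi^{-1}(z)$, both meeting $N$, such that each point of $N$ lies in exactly one of them. Let $\ba_i$ be the ideal sheaf of $N_i$. Choose $H$ so that both $\ba_i(H)$ are globally generated, and set $V_i=H^0(X,\ba_i(H))t\subseteq S_1$. Since $G$ has bounded poles, $S'_0=O$, and there is a nonzero homogeneous $b\in S$ with
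\begin{equation}
\label{eq:b}
b^mS'_m\subseteq S\quad\text{for all }m\ge0.
\end{equation}

\smallskip\noindent\textit{Step 1: The filtration.}
Let $\sN$ be the set of valuations centered on $X$ with
\[
A_{X,D}(v)\le-1\quad\text{and}\quad v(\m_z)\ge1.
\]
By Corollary~\ref{cor:detect}, $\sN=\sN_1\sqcup\sN_2$, according as the center lies in $N_1$ or $N_2$. By the same corollary, each $\sN_i$ contains an integer-valued divisorial valuation $v_i$.

For homogeneous $f\in S'$, set $\nu_i(f)=\inf_{v\in\sN_i}v(f)$. Let $R$ be the span of the homogeneous $f\in S'$ with $\nu_1(f),\nu_2(f)\ge0$. It is a graded ring with $S\subseteq R\subseteq S'$. Let $I_\lambda$ be the span of the homogeneous $f\in R$ with
\[
\nu_1(f)+\nu_2(f)\ge2\lambda.
\]
For $\lambda>0$, one has $I_\lambda\cap O\subseteq\m_z\subseteq I_1$. Thus $(I_\lambda)$ is a filtration on $R$. Let $\Gamma$ be as in Proposition~\ref{prop:shilov}.

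\smallskip\noindent\textit{Step 2: Maps of small degree.}
Write $K_X+D=\sum r_jC_j$, with the $C_j$ effective Cartier divisors and $r_j\in\R$. Let $\epsilon\in\Z_{(p)}$ be positive. By nefness, $\epsilon H-\sum r_jC_j$ is ample. Choose $r'_j\in\Z_{(p)}\cap[r_j,r_j+\epsilon]$ such that $\epsilon H-\sum r'_jC_j$ is still ample. Then choose $q=p^e$ such that $(q-1)\epsilon$ and all $(q-1)r'_j$ are integers, and
\[
L=(q-1)\Big(\epsilon H-\sum r'_jC_j\Big)
\]
is globally generated. For nonzero $h\in H^0(X,L)$, define
\[
\phi(f)=T^e_{\eta\wedge d\log t}\big(ht^{(q-1)\epsilon}f\big).
\]
This map sends homogeneous elements to homogeneous elements. It preserves $S'$ by (T1), because $\sum r'_jC_j\ge K_X$ on $X\setminus G$.

Let $v$ be centered on $X$, let $\sigma\in\R$, and let $w$ be the graded extension of $v$ with $w(t)=v(H)+\sigma$. By \eqref{eq:delta} and Lemma~\ref{lem:basic}~(5),
\begin{equation}
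\label{eq:phi}
\frac{\delta_w(\phi)}{q-1}=A_\eta(v)-\frac{v(h)}{q-1}-\epsilon\,w(t)\le A_{X,D}(v)-\sum(r'_j-r_j)v(C_j)-\epsilon\sigma.
\end{equation}
Equality holds if $h$ generates $\sO_X(L)$ at the center of $v$. Taking $v\in\sN$ and $\sigma=0$, we obtain $v(\phi f)\ge1+(v(f)-1)/q$. Hence $\phi$ preserves $R$ and has gain $1$.

Fix one of these maps, defined by a section $h_0$. Choose a nonzero $c\in S_d$, with $d\ge1$, that vanishes on the singular locus of $X$ and on the supports of $K_X$, $D$, $H$, and $\dv(h_0)$. Then $R[1/c]=B[t,t^{-1}]$, where $\Spec B$ is the open subset of $X$ on which $c$ does not vanish. By (T2), $c$ is a weak test element for the chosen map.

Now let $w\in\Gamma$ satisfy $w(c)<\infty$. By Proposition~\ref{prop:shilov}~(1), $w$ is a graded valuation of $K(t)$. Its restriction $v$ to $K$ is nonnegative on $O$, so has a center on $X$, and $v(\m_z)\ge1$. Write $w(t)=v(H)+\sigma$. Proposition~\ref{prop:shilov}~(2) gives $\delta_w(\phi)\le-(q-1)$ for all the maps $\phi$ above. Choose $h$ so that equality holds in \eqref{eq:phi}, and let $\epsilon$ tend to zero. We obtain $A_{X,D}(v)\le-1$. In summary,
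\begin{equation}
\label{eq:return}
w\in\Gamma\ \text{ and }\ w(c)<\infty\quad\Longrightarrow\quad w|_K\in\sN.
\end{equation}

\smallskip\noindent\textit{Step 3: The effect of separation.}
Fix $M>1$. By Lemma~\ref{lem:basic}~(6), the set of $v\in\sN$ with $v(c)\le2M$ is compact. The continuous function $v(\ba_1\ba_2)$ is positive there, and equals $v(\ba_i)$ on $\sN_i$. Hence, for all sufficiently large $j$,
\begin{equation}
\label{eq:cy}
\nu_i(cy^j)\ge2M\quad\text{for }y\in V_i\text{ and }i=1,2.
\end{equation}
In particular, these elements $cy^j$ lie in $I_M$. For such $j$, we claim that
\begin{equation}
\label{eq:gap}
f\in R_m,\quad m\ge1,\quad \nu_1(f),\nu_2(f)\ge sm\quad\Longrightarrow\quad\bar\nu(c^mf^j)\ge(js+M)m.
\end{equation}
We check the bound at each $w\in\Gamma$. It is trivial if $w(c)=\infty$. Otherwise, let $v$ and $\sigma$ be as in Step~2. By \eqref{eq:return}, the center of $v$ misses one of the $N_i$, so $v(y)=0$ for some $y\in V_i$. Thus $w(c)+j\sigma=w(cy^j)\ge M$. Also $v(f)\ge sm$, again by \eqref{eq:return}. Therefore
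\[
w(c^mf^j)=m(w(c)+j\sigma)+jv(f)\ge(M+js)m.
\]

\smallskip\noindent\textit{Step 4: A convex function.}
For a valuation $u$ centered on $X$, and $(s_1,s_2)\in\R^2$, set
\[
\psi_u(s_1,s_2)=\inf\{u(f)/m\mid m\ge1,\ 0\ne f\in R_m,\ \nu_1(f)\ge s_1m,\ \nu_2(f)\ge s_2m\}.
\]
The set is nonempty because $\m_z\ne0$, and is bounded below by $-u(b)$ because of \eqref{eq:b}. The function $\psi_u$ is nondecreasing in each variable, and $\psi_u(0,0)\le0$. Multiplying sections shows that it is midpoint convex. Being locally bounded, it is convex and locally Lipschitz. We claim that
\begin{equation}
\label{eq:cross}
s>0\ \text{ and }\ \psi_u(s,0)=\psi_u(0,s)\quad\Longrightarrow\quad\psi_u(s,0)\le0.
\end{equation}

Fix $u$ and $s>0$. Take $M>1$ and $j\ge M$ as in Step~3, and set
\[
s'=\frac{js}{j+d},\qquad\ell=\frac{M-1}{j+d}.
\]
Let $f\ne0$ be as in \eqref{eq:gap}. The element $c^mf^j$ has degree $(j+d)m$, and $(js+M)m$ is strictly greater than $(s'+\ell)$ times this degree. So some power $g$ of it, say of degree $m'$, lies in $I_{(s'+\ell)m'}$. Moreover, $\nu_1(g),\nu_2(g)\ge s'm'$.

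Write $g$ as a sum of elements of $R_{m'}$ on which $\nu_1+\nu_2\ge2(s'+\ell)m'$, and group them according to which of $\nu_1,\nu_2$ is larger. This gives $g=g_1+g_2$ with $\nu_i(g_i)\ge(s'+\ell)m'$. Subtracting from $g$ shows that $\nu_2(g_1),\nu_1(g_2)\ge s'm'$. Since $u(g)\ge\min\{u(g_1),u(g_2)\}$, taking the infimum over $f$ yields
\[
\min\{\psi_u(s'+\ell,s'),\ \psi_u(s',s'+\ell)\}\le\frac{u(c)+j\psi_u(s,s)}{j+d}.
\]
Now $s-s'=sd/(j+d)$, and $\psi_u$ is Lipschitz on $[0,s+1]^2$. Hence
\[
\min\{\psi_u(s+\ell,s),\ \psi_u(s,s+\ell)\}\le\psi_u(s,s)+\frac{C\ell}{M-1},
\]
with $C$ independent of $M$ and $j$. By convexity, the smaller of the two right partial derivatives of $\psi_u$ at $(s,s)$ is at most $C/(M-1)$. As $M$ is arbitrary, one of them is zero.

By symmetry, suppose that it is the first. Then the nondecreasing convex function $\psi_u(\cdot,s)$ is constant on $[0,s]$. Under the hypothesis of \eqref{eq:cross}, we get $\psi_u(s,s)=\psi_u(0,s)=\psi_u(s,0)$. Since $\psi_u(\cdot,0)\le\psi_u(\cdot,s)$, with equality at $s$, the right derivative of $\psi_u(\cdot,0)$ at $s$ is also zero. Thus $\psi_u(s,0)=\psi_u(0,0)\le0$, proving \eqref{eq:cross}.

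We apply this to $u=v_1$, for which $\psi_{v_1}(s,0)\ge s$. Choose $y\in V_2$ with $v_1(y)=0$, and take $M$ with $2M>v_1(c)$. For $s=2M/(j+d)$, the element $cy^j$ of \eqref{eq:cy} shows that $\psi_{v_1}(0,s)<s$. By \eqref{eq:cross} and the intermediate value theorem, and by symmetry,
\begin{equation}
\label{eq:ends}
\psi_{v_1}(s,0)>\psi_{v_1}(0,s)\quad\text{and}\quad\psi_{v_2}(s,0)<\psi_{v_2}(0,s)\qquad\text{for all }s>0.
\end{equation}

\smallskip\noindent\textit{Step 5: A path from $v_1$ to $v_2$.}
Let $X_1\to X$ be a birational contraction such that $\m_z\sO_{X_1}$ is invertible, and $v_1,v_2$ correspond to prime divisors $E_1,E_2$ on $X_1$. By de~Jong's theorem \cite[Theorem~4.1]{dJ}, there is an alteration $Y\to X_1$, with $Y$ smooth, such that the preimage of the union of $\pi^{-1}(z)$ and the zero divisor of $b$ is a simple normal crossing divisor. The fiber $Y_z$ is a union of its components.

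Each connected component of $Y_z$ maps onto the fiber $(X_1)_z$. To see this, let $Y\to Y'\to X_1$ be the Stein factorization. The first map has connected fibers. The second is finite, and is open by going-down, since $X_1$ is normal. So the image of a connected component is open and closed in $(X_1)_z$, which is connected.

There is therefore a chain $F_0,\dots,F_r$ of distinct components of $Y_z$, each meeting the next, with $F_0$ dominating $E_1$ and $F_r$ dominating $E_2$. At a generic point of $F_i\cap F_{i+1}$, take the monomial valuations with weights $(1-\theta,\theta)$, where $0\le\theta\le1$, and let $u_{i+\theta}$ be their restrictions to $K$. This defines $u_\tau$ for $\tau\in[0,r]$, and $u_0,u_r$ are positive multiples of $v_1,v_2$.

On each interval $[i,i+1]$, the function $u_\tau(f)$ is continuous and concave for nonzero homogeneous $f\in S$, and is affine for $f=b$. By \eqref{eq:b}, it is continuous and concave for all nonzero homogeneous $f\in R$. Hence $\tau\mapsto\psi_{u_\tau}(s_1,s_2)$ is finite, concave, and upper semicontinuous on $[i,i+1]$, and so is continuous there.

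For an integer $i$, the valuation $u_i$ is divisorial with center $z$ on $Z$. Applying \eqref{eq:izumi} to $u_i$, $v_1$, and the elements $b^mf$, we obtain
\[
\psi_{u_i}(s,0)\ge s/C-u_i(b)-\deg b-1.
\]
Fix $s$ so large that these bounds are all positive. By concavity, $\psi_{u_\tau}(s,0)>0$ for every $\tau\in[0,r]$. By \eqref{eq:cross}, the continuous function $\psi_{u_\tau}(s,0)-\psi_{u_\tau}(0,s)$ has no zero. By \eqref{eq:ends}, it changes sign. This is a contradiction.
\end{proof}

The rest of Theorem~A follows by perturbing the boundary.

\begin{cor}
\label{cor:nklt}
Let $(X,D)$ be a pair such that $-(K_X+D)$ is $\pi$-nef and the negative part of $D$ is very exceptional over $Z$. Assume one of the following:
\begin{enumerate}[\quad\rm(1)]
\item $-(K_X+D)$ is $\pi$-ample,
\item $(X,D)$ has a log resolution, and $-(K_X+D)$ is $\pi$-big,
\item $(X,D)$ has a log resolution, and $\Nklt(X,D)$ does not dominate $Z$.
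\end{enumerate}
Then $\Nklt(X,D)\cap\pi^{-1}(z)$ is connected for each closed point $z\in Z$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:poles}, the negative part of each boundary constructed below has bounded poles.

(1) Given two points of $\Nklt(X,D)\cap\pi^{-1}(z)$, choose divisors of log discrepancy at most zero whose centers $W_1,W_2$ contain them. Let $\mu\colon Y\to X$ be the normalized blow-up of the ideal $\ba$ of $W_1\cup W_2$, with $\ba\sO_Y=\sO_Y(-F)$. Define $D_Y$ by
\[
K_Y+D_Y=\mu^*(K_X+D)+\epsilon F.
\]
For small $\epsilon>0$, the divisor $-(K_Y+D_Y)$ is ample over $Z$. Since $A_{Y,D_Y}(v)=A_{X,D}(v)-\epsilon v(\ba)$, we have
\[
\mu(\Nlc(Y,D_Y))=\Nlc(X,D)\cup W_1\cup W_2\subseteq\Nklt(X,D).
\]
By Theorem~\ref{thm:nlc}, this set meets $\pi^{-1}(z)$ in a connected set, which contains the two given points.

(2), (3) Let $Y$ be a log resolution, $D_Y$ the crepant pullback of $D$, and $P=-(K_Y+D_Y)$. By Lemma~\ref{lem:basic}~(4), $\Nklt(Y,D_Y)$ is the reduced divisor $E$ formed by the components with coefficient at least one. It maps onto $\Nklt(X,D)$.

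There is an effective $\R$-divisor $F$, with support containing $E$, such that $P-\epsilon F$ is nef over $Z$ for $0\le\epsilon\le1$. In case~(2), write $P$ as the sum of an ample divisor and an effective divisor $F_0$, and let $F$ be $F_0$ plus a small multiple of $E$. In case~(3), take the divisor of a nonzero element of $O$ that vanishes on the image of $E$.

Let $d\in[0,1)$ be an upper bound for those coefficients of $D_Y$ that are less than one. If the center of $v$ is not in $E$, then $A_{Y,D_Y}(v)\ge(1-d)A_{Y,0}(v)$ by Lemma~\ref{lem:basic}~(4). Applying (T2) on finitely many affine charts gives a constant $C$ with $v(F)\le CA_{Y,0}(v)$ for all $v$. Hence $\Nlc(Y,D_Y+\epsilon F)=E$ for small $\epsilon>0$, and Theorem~\ref{thm:nlc} applies.
\end{proof}

Nefness alone does not suffice in Corollary~\ref{cor:nklt}, as two reduced points on $\mathbb P^1$ show. We close with an application to degenerations, whose counterpart in characteristic zero is the connectedness theorem of Musta\c t\u a-Nicaise \cite{MN} for the Kontsevich-Soibelman skeleton.

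\begin{cor}
\label{cor:skeleton}
Let $\pi\colon X\to Z$ be a contraction from a smooth variety to a curve, such that $\pi^*z=\sum m_iE_i$ has simple normal crossing support. Suppose that the canonical class of the generic fiber is torsion, and write $K_X\sim_\Q\sum(a_i-1)E_i$ over a neighborhood of $z$. Then the union of the components $E_i$ that minimize $a_i/m_i$ is connected.
\end{cor}

\begin{proof}
Let $\lambda$ be the minimum, and set $D=\sum(1-a_i+\lambda m_i)E_i$. After shrinking $Z$, we have $K_X+D\sim_\Q0$. The coefficients of $D$ are at most one, with equality exactly at the minimizing components. So their union is $\Nklt(X,D)$, and the negative part of $D$ is very exceptional. Apply Corollary~\ref{cor:nklt}~(3).
\end{proof}

\end{document}
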